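# Torsion algebraic cycles on Godeaux–Serre varieties of small dimension

Claude

*Autonomous unpublished manuscript*

Totaro found the first torsion cycles that vanish in Deligne cohomology without being algebraically equivalent to 0 [**15**]. They lie on Godeaux–Serre varieties (quotients of complete intersections by free actions of finite groups) and are pulled back from classifying spaces. For the Heisenberg group $G$ of order 32, he defined a class $C\in CH^2BG$ which is 0 in mod 2 cohomology, and he showed by means of complex cobordism that $C$ is not divisible by 2 on a Godeaux–Serre variety of dimension 7. The torsion cycle is the product $\alpha$ of $C$ with the generator of $CH^1B\mathbf Z/2$, on a Godeaux–Serre variety of dimension 15.

From an integral form of Nori's Lefschetz conjecture, Totaro predicted that $\alpha$ survives on very general complete intersections of high degree down to dimension 4, although cobordism cannot detect it below dimension 8 ([**15**], section 8, Remark 1). The same conjecture suggests that a very general Godeaux–Serre variety $X$ of high degree, for any finite group $\Gamma$, has the Chow groups of $B\Gamma\times B\mathbf G_m$ in all codimensions less than $\dim X$. See [**16**], section 5, which has partial results in codimension 2. In this paper we confirm the prediction about $\alpha$, and we prove a range of cases of the injectivity half of the general statement.

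First, we bring Totaro's two cycles down from dimensions 7 and 15 to dimensions 3 and 4, keeping the groups, the cycles and the field of definition $\mathbf Q$ (Theorem 7.1). Both dimensions are optimal. In particular, there is a Godeaux–Serre variety of dimension 15 over $\mathbf Q$ such that $\alpha$ is not even divisible by 2 on a very general complete intersection fourfold in it, of any sufficiently large degrees. The same construction gives torsion 1-cycles of this kind in every dimension at least 4.

Second, suppose that $B\Gamma$ has the Chow Künneth property, as it does for abelian groups, their wreath products, and the symmetric groups [**18**]. Let $X$ be a very general Godeaux–Serre variety of dimension $n$ whose degrees are sufficiently large and divisible, and let $i<n$. We show that $CH^i(B\Gamma\times B\mathbf G_m)$ injects into the group of cycles on $X$ modulo algebraic equivalence if $2i\le n+2$, and that the map is injective modulo every integer if $2i\le n+1$ (Corollary 5.2). For $i\le 3$, the first statement covers the whole conjectured range of dimensions. For $i\geq 4$ it falls short of that range; section 8 lists what is left open.

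Since Totaro's paper, torsion in the Griffiths group with trivial Abel–Jacobi invariant has been found on fivefolds by Soulé and Voisin [**14**], and in infinite quantity by Schreieder [**13**] and Alexandrou [**1**]. Their varieties are very general products, and their results do not concern the restriction of a given cycle to complete intersections. Threefolds on which the cycle map modulo an integer is not injective have long been known; see for example Bloch and Esnault [**2**].

Here is an outline of the proofs. We let a Godeaux–Serre variety degenerate until the group action is no longer free, and we keep an open part of the limit. For a smooth open variety $U$ there is a cycle map to a group $E^iU$, the cohomology of a compactification modulo classes from the boundary divisors. This is a weight homology group in the sense of Gillet and Soulé [**6**]. It detects $\alpha$, and unlike cobordism it continues to do so on subvarieties of small dimension.

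That last point rests on Nori's connectivity theorem [**11**] and on an integral refinement of it, Theorem 3.1. The idea of playing monodromy against a constraint that holds at one place is due to Bloch and Esnault [**2**], who used a place of ordinary reduction. Testing a class by an iterated residue on a degenerate fiber goes back to Gabber [**3**].

The examples over $\mathbf Q$ need no Hodge theory. They come from an explicit affine variety over $k(t)$ whose points at infinity all have even degree. This device is Mohan Kumar's [**10**], and Lange has recently used a similar parity count [**9**]. We pass to $\mathbf Q$ by reduction modulo a prime, following Hassett–Tschinkel and Totaro [**17**].

**1. Godeaux–Serre varieties and specialization.** Unless we say otherwise, varieties are quasi-projective over $\mathbf C$. A very general point is one outside a countable union of proper closed subsets. We write $Z^i_{\rm alg}X$ for $CH^iX$ modulo algebraic equivalence, a countable group. Algebraically trivial classes form a divisible group, so $Z^i_{\rm alg}X/m=CH^iX/m$ for $m>0$. We also allow $m=0$.

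Let $\Gamma$ be a finite group. Call a representation $V$ *$n$-free* if $\dim P(V)>n$ and the points of $P(V)$ with nontrivial stabilizer form a set of codimension greater than $n$. Let $U_V\subset P(V)/\Gamma$ be the quotient of the open set where $\Gamma$ acts freely. By the definition of the Chow ring of a classifying space [**16**] and the projective bundle theorem,
$$CH^iU_V=CH^i(B\Gamma\times B\mathbf G_m)\qquad\text{for } i\le n.$$

The line bundle $O(|\Gamma|)$ descends to an ample, globally generated line bundle on the normal variety $P(V)/\Gamma$. So $\dim P(V)-n$ general invariant forms, of degrees divisible by $|\Gamma|$, cut out a smooth projective $n$-fold $X\subset U_V$. Any smooth projective complete intersection in $U_V$ defined by invariant forms is called a *Godeaux–Serre variety*.

We will use the following standard facts.

**Lemma 1.1** *Let $\mathcal X\to S$ be a smooth quasi-projective morphism, $z\in CH^i\mathcal X$, and $m\geq0$.*

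*(a) Let $S$ be the spectrum of a discrete valuation ring. If $z$ is 0 in $Z^i_{\rm alg}/m$ of the geometric generic fiber, then the same holds on the geometric special fiber.*

*(b) Let $S$ be a smooth complex variety. If $z$ is nonzero in $Z^i_{\rm alg}/m$ of some geometric fiber, over any point of the scheme $S$, then the same holds on the very general fiber.*

**Proof.** For (a), use the specialization map of [**5**], section 20.3. It respects algebraic equivalence. Indeed, after a finite extension, the curve parametrizing an equivalence has a regular proper model with connected special fiber, and the family of cycles extends over this model.

Specialization also shows that vanishing in $Z^i_{\rm alg}/m$ is unaffected by an extension of algebraically closed fields. In (b), therefore, $z$ is nonzero on the geometric generic fiber by (a). If everything is defined over a countable algebraically closed field $k_0$, then $z$ is nonzero on the fiber over each complex point which is generic over $k_0$. QED

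**2. Nori's theorem.** Let $M$ be a smooth projective variety of dimension $n+c$, with $c\geq1$, and let $L$ be a very ample line bundle on $M$. Let $S$ be a finite-dimensional vector space with a surjective linear map to $\bigoplus_{k=1}^c H^0(M,L^{d_k})$. For $s\in S$, let $Y_s\subset M$ be the zero scheme of $s$. Let $S^\circ\subset S$ be the open set where $Y_s$ is smooth of dimension $n$. For a morphism $T\to S$, we write $Y_T\subset M\times T$ for the pulled-back family.

**Theorem 2.1** (Nori [**11**], Theorem 4) *If all the degrees $d_k$ are sufficiently large, then*
$$H^q(M\times T,Y_T;\mathbf Q)=0\qquad\text{for } q\le 2n,$$
*for every smooth morphism $T\to S^\circ$.*

Assume that the degrees are this large. Let $Y$ be the geometric generic fiber, over $\overline{\mathbf C(S)}$. A cycle $\gamma$ of codimension $j<n$ on $Y$ spreads out to a cycle $Z$ on $Y_T$, for some connected $T$ étale over $S^\circ$. By Nori's theorem, $[Z]$ is the restriction of a unique class in $H^{2j}(M\times T,\mathbf Q)$. Restricting that class to $M\times\{t\}$ gives an element
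$$a(\gamma)\in H^{2j}(M,\mathbf Q),$$
which we call the *ambient class* of $\gamma$. It is independent of $t$, and it does not change when $T$ is replaced by a variety étale over $T$. So it depends only on $\gamma$, and it is additive in $\gamma$.

**Lemma 2.2** *(a) If $\gamma$ is algebraically equivalent to 0, then $a(\gamma)=0$.*

*(b) If $z\in CH^jM$, then $a(z|_Y)=[z]$.*

*(c) Let $\iota:D\to M$ be the inclusion of a smooth divisor, and let the degrees be sufficiently large for $D$ as well. For a cycle $\gamma$ of codimension $j-1$ on $Y\cap D$, we have $a(\iota_*\gamma)=\iota_*a(\gamma)$.*

**Proof.** An algebraic equivalence spreads out to a cycle on $Y_{T'}$, where $T'\to T$ is a smooth family of connected curves with two sections. Its class extends to $M\times T'$ by Nori's theorem. Pulling back along the two sections gives two classes on $M\times T$ with the same restriction to $M$, because $T'$ is connected. This proves (a). Part (b) is clear.

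In (c), $S$ maps onto $\bigoplus H^0(D,L^{d_k})$ for large degrees, and $j-1<n-1$. So $a(\gamma)\in H^{2j-2}(D,\mathbf Q)$ is defined. After shrinking $T$, the subvarieties $Y_T$ and $D\times T$ are transverse. Then pushforward from $D\times T$ commutes with restriction to $Y_T$, and also with restriction to $M\times\{t\}$. QED

**3. Integrality of the ambient class.**

**Theorem 3.1** *Let $j<n$ and $2j\le n+1$. If the degrees are sufficiently large, then $a(\gamma)$ is in the image of $H^{2j}(M,\mathbf Z)$ for every cycle $\gamma$ of codimension $j$ on $Y$.*

For $M=\mathbf P^4$, this is the divisibility of the degrees of curves on a threefold of large degree which Griffiths and Harris conjectured [**7**]. Here it serves as a tool, and we need it for arbitrary $M$.

We have to show that $a(\gamma)$ takes integer values on $H_{2j}(M,\mathbf Z)$. If $2j\le n$, this holds because $H_{2j}(Y_s,\mathbf Z)$ maps onto $H_{2j}(M,\mathbf Z)$ by the Lefschetz hyperplane theorem. For the rest of the section, then, let $n=2j-1\geq3$, and assume $d_1\geq n+2$. Homology has integer coefficients.

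We begin by constructing a test class. Let $M'\subset M$ be a smooth $(n+1)$-fold cut out by sections $f_2,\dots,f_c$ of $L^{d_2},\dots,L^{d_c}$. Choose a point $P\in M'$ and sections $\sigma,\sigma_0,\dots,\sigma_n$ of $L$ such that the functions $x_k=\sigma_k/\sigma$ are local coordinates on $M'$ centered at $P$. Fix $\epsilon>0$ so small that the closed polydisc $|x_k|\le\epsilon$ lies in the coordinate chart. Let $N$ be a contractible neighborhood of this polydisc in $M$. Put
$$g=x_0x_1\cdots x_n(\epsilon-x_0-\dots-x_n),$$
and let $s_0\in S$ be a point over $(\sigma^{d_1}g,f_2,\dots,f_c)$.

For radii $0<\epsilon_k<\epsilon/(2n)$, the torus
$$\Theta=\{x_0=0,\ |x_1|=\epsilon_1,\ \dots,\ |x_n|=\epsilon_n\}$$
lies in the smooth locus of $Y_{s_0}$. So it deforms to a torus $\Theta_s\subset Y_s\cap N$ for all $s$ in a small ball $\Omega$ around $s_0$. A chain in $N$ with boundary $\Theta_s$ gives a well-defined class
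$$b_s\in H_{n+1}(M,Y_s).$$
Tori with different radii are isotopic in the smooth locus of $Y_{s_0}$. Hence $b_s$ is independent of the radii once $s$ is close enough to $s_0$.

**Lemma 3.2** *For $s\in\Omega\cap S^\circ$, the orbit of $b_s$ under $\pi_1(S^\circ,s)$ generates $H_{n+1}(M,Y_s)$.*

**Proof.** The classes $b_s$ form a flat section over the connected set $\Omega\cap S^\circ$. So we may choose $s$ as we like.

Let $\eta>0$ be a small regular value of $g$ on the real simplex $x_k>0$, $\sum x_k<\epsilon$. The set $\Sigma$ where $g=\eta$ in this simplex is a compact $n$-manifold in the smooth locus of the complex hypersurface $g=\eta$. It bounds the region $g\geq\eta$.

On the hypersurface $g=\eta$, the deformed torus is given by $|x_k|=\epsilon_k$ for $k\geq1$, with $x_0$ the small root of the equation. It meets $\Sigma$ only at the point where $x_k=\epsilon_k$ for all $k\geq1$. The intersection is transverse, since in the coordinates $x_1,\dots,x_n$ the two tangent spaces are $i\mathbf R^n$ and $\mathbf R^n$. Perturbing the first equation slightly, we get $s\in\Omega\cap S^\circ$ with $Y_s\subset M'$, and a class $[\Sigma]\in H_nY_s$ which dies in $M$ and satisfies $\partial b_s\cdot[\Sigma]=\pm1$.

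Now choose a Lefschetz pencil on $M'$ containing $Y_s$. We use three facts from Lefschetz theory ([**8**], sections 3–7).

- The thimbles $e$ generate $H_{n+1}(M',Y_s)$. Since $H_{n+1}(M,M')=0$, they also generate $H_{n+1}(M,Y_s)$.
- The vanishing cycles $\partial e$ are conjugate under monodromy, up to sign.
- The loop attached to a thimble $e$ acts on relative classes by $b\mapsto b\pm(\partial b\cdot\partial e)\,e$.

Let $\Lambda$ be the subgroup generated by the orbit of $b_s$, and fix a thimble $e$. By the first two facts, $[\Sigma]=\sum_l n_lh_l(\partial e)$ for some integers $n_l$ and monodromy operators $h_l$. Then $b=\sum_l n_lh_l^{-1}b_s$ lies in $\Lambda$ and has $\part\! b\cdot\partial e=\pm1$, where $\part\! b=\partial b$ is its boundary. By the third fact, $e\in\Lambda$. QED

**Proof of Theorem 3.1.** Spread $\gamma$ out to a cycle $Z$ on $Y_T$, where $T$ is a connected finite étale cover of a dense open set $S'\subset S^\circ$. We can assume that the support $|Z|$ has codimension $j$ in every fiber. Since $2j+1\le2n$, Nori's theorem gives an isomorphism of mixed Hodge structures [**4**]
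$$H^{2j}(M\times T,\,Y_T-|Z|;\mathbf Q)\;\cong\;H^{2j}(Y_T,\,Y_T-|Z|;\mathbf Q).$$
The right side is a sum of copies of $\mathbf Q(-j)$. So the class of $Z$ on the right corresponds to a class $\rho$ of weight $2j$ on the left. The image of $\rho$ in $H^{2j}(M\times T,\mathbf Q)$ is the class used to define $a(\gamma)$.

For $t\in T$, consider the exact sequence
$$H_{2j}(Y_t,Y_t-|Z_t|)\to H_{2j}(M,Y_t-|Z_t|)\to H_{2j}(M,Y_t)\to0.$$
The class $\rho$ takes integer values on the first group. It therefore induces a homomorphism
$$\nu_t:H_{n+1}(M,Y_t)\to\mathbf Q/\mathbf Z,$$
which is locally constant in $t$. On classes from $H_{2j}M$, the map $\nu_t$ is the reduction of $a(\gamma)$ modulo $\mathbf Z$. So it suffices to show that $\nu_t=0$.

Choose a line $\ell\subset S$ through $s_0$ which meets $S'$. We will show that $\nu_t(b_s)=0$ for $s\in\ell-\{s_0\}$ close to $s_0$ and for *every* $t\in T$ over $s$. Since $\pi_1S'$ maps onto $\pi_1S^\circ$, this implies that $\nu_t$ vanishes on the whole monodromy orbit of $b_s$. Lemma 3.2 then finishes the proof.

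Consider one of the finitely many branches over $s_0$ of the inverse image of $\ell$ in $T$. It is given by a smooth affine curve $\overline R$ with a point $0$, and a map $\overline R\to\ell$ which sends $0$ to $s_0$ and lifts to $T$ on $R=\overline R-\{0\}$. We can assume that $0$ is defined by a function $\lambda$ on $\overline R$.

Let $Y^\circ$ be the locus where $Y_{\overline R}$ is smooth of relative dimension $n$ over $\overline R$, with the closure of $|Z|_R$ removed. Both members of the pair $(M\times\overline R,Y^\circ)$ are smooth over $\overline R$. So there is a residue map along the fiber over $0$, which is a morphism of mixed Hodge structures:
$$\operatorname{Res}:H^{2j+1}(M\times R,Y^\circ_R;\mathbf Q)\to H^{2j}(M,Y_0^\circ;\mathbf Q)(-1).$$
The class $[\lambda]\in H^1(R,\mathbf Q)$ has weight 2. Therefore
$$\rho_0:=\operatorname{Res}(\rho\cup[\lambda])\in W_{2j}H^{2j}(M,Y_0^\circ;\mathbf Q).$$

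Let $F$ be a smooth connected affine neighborhood of $P$ in the divisor $\{x_0=0\}$ of $M'$. Then $F^\circ=F\cap Y^\circ_0$ is a dense open subset of $F$. For $\epsilon_1\ll\epsilon_2\ll\dots\ll\epsilon_n\ll\epsilon$, the torus $\Theta$ lies in $F^\circ$. Moreover, evaluation on $\Theta$ is, up to sign, the iterated residue along the flag
$$F\supset\{x_1=0\}\supset\{x_1=x_2=0\}\supset\dots\supset\{P\}.$$
This is a morphism $H^n(F^\circ,\mathbf Q)\to\mathbf Q(-n)$, and so it kills $W_{2n-1}$.

Let $b_0\in H_{n+1}(F,F^\circ)$ be the class of the cone over $\Theta$ in the polydisc. We have $H^{n+1}(F,\mathbf Q)=0$, since $F$ is affine of dimension $n$. By strictness of the weight filtration, the restriction of $\rho_0$ to $(F,F^\circ)$ is the coboundary of a class in $W_{2j}H^n(F^\circ,\mathbf Q)$. Since $2j<2n$, that class vanishes on $\Theta$. Thus $\rho_0(b_0)=0$.

Finally, the residue is dual to forming the tube over a small circle around $0$ in $\overline R$. The tube over $b_0$ is swept out by relative cycles representing the classes $b_s$, with boundaries disjoint from $|Z|$. The class $[\lambda]$ has degree 1 on the circle. So the value of $\rho$ on each of these relative cycles is $\pm\rho_0(b_0)=0$. Hence $\nu_t(b_s)=0$ for all $t$ near $0$ on this branch. QED

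**4. A cycle map for open varieties.** Let $U$ be a smooth variety. A *good compactification* of $U$ is a smooth projective variety $M\supset U$ such that $M-U$ is a divisor with simple normal crossings. Write $\overline H^q$ for integral cohomology modulo torsion, and define
$$E^iU=\overline H^{2i}M\Big/\sum_D\iota_{D*}\overline H^{2i-2}D,$$
where $D$ runs over the components of $M-U$. Sending a cycle to the class of its closure gives a homomorphism
$$Z^i_{\rm alg}U\to E^iU.$$

**Lemma 4.1** *Let $f:M'\to M$ be a morphism between good compactifications of $U'$ and $U$, with $f(U')\subset U$.*

*(a) The map $f^*$ induces a map $E^iU\to E^iU'$, compatible with cycle classes.*

*(b) Suppose that $f$ maps $U'$ isomorphically onto an open subset of $U$ whose complement has codimension greater than $i$. Then $f_*$ induces a map $E^iU'\to E^iU$, compatible with cycle classes.*

**Proof.** In (a), let $D$ be a boundary component of $M$. Then $f^*D=\sum m_kD_k'$, where the $D_k'$ are boundary components of $M'$. It follows that $f^*\iota_{D*}x=\sum m_k\,\iota_{D_k'*}(f|_{D_k'})^*x$.

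In (b), the image of a boundary component $D'$ of $M'$ is disjoint from $f(U')$. So either it lies in a boundary component of $M$, or it has codimension greater than $i$. In the first case, $f_*\iota_{D'*}x$ comes from that component. In the second case it is 0, for reasons of dimension. QED

In particular, the vanishing of the class of a cycle in $E^iU/m$ does not depend on $M$. (The group $E^iU$ itself is independent of $M$ [**6**], but we will not need that.)

Following [**18**], a scheme $Q$ has the *Chow Künneth property* if $CH_*Q\otimes CH_*Y\to CH_*(Q\times Y)$ is an isomorphism for all separated schemes $Y$ of finite type. For $B\Gamma$, the property means that $CH^*B\Gamma\otimes CH_*Y$ maps isomorphically to the equivariant Chow groups $CH_*^\Gamma Y$, where $\Gamma$ acts trivially on $Y$. The next proof is a decomposition of the diagonal, in the style of [**18**].

**Proposition 4.2** *Suppose that $B\Gamma$ has the Chow Künneth property. If $V$ is $n$-free and $i\le n$, then $CH^iU_V\to E^iU_V$ is split injective.*

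**Proof.** We first prove the same statement for any smooth variety $Q$ with the Chow Künneth property. Let $M$ be a good compactification of $Q$, and let $\Delta\subset Q\times M$ be the graph of the inclusion. Let $\sum y_l\otimes w_l$ be the component of $[\Delta]$ in $CH^iQ\otimes CH_iM$. Define
$$\phi:\overline H^{2i}M\to CH^iQ,\qquad\phi(x)=\sum\langle x,w_l\rangle\,y_l.$$
Then $\phi[z]=z|_Q$ for $z\in CH^iM$. For a boundary component $D$, the graph $\Delta$ does not meet $Q\times D$. So $\sum y_l\otimes\iota_D^*w_l=0$ in $CH^iQ\otimes CH_{i-1}D$, and hence $\phi\circ\iota_{D*}=0$. Thus $\phi$ gives a left inverse $E^iQ\to CH^iQ$.

Next, let $V'$ be a faithful representation of $\Gamma$. Let $\mathcal H=\operatorname{Hom}(\mathbf C^h,V')$ with $h\geq\dim V'+i$, and let $\mathcal H^\circ\subset\mathcal H$ be the set of surjective maps. Its complement has codimension greater than $i$. Put $Q=(P(V)\times\mathcal H^\circ)/\Gamma$.

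We claim that $Q$ has the Chow Künneth property. Let $\mathcal E$ be the space of pairs consisting of a hyperplane in $V'$ and a linear map from $\mathbf C^h$ into that hyperplane. It is a vector bundle over $P(V'^*)$. The map $\mathcal E\to\mathcal H-\mathcal H^\circ$ is proper, and its fibers are projectivized vector spaces. So for every $Y$ there is an exact sequence
$$CH_*^\Gamma(P(V)\times\mathcal E\times Y)\to CH_*^\Gamma(P(V)\times\mathcal H\times Y)\to CH_*(Q\times Y)\to0.$$
The first two terms satisfy the Künneth formula in $Y$, by homotopy invariance and the projective bundle theorem. Therefore the third does too.

Finally, let $U'\subset Q$ be the inverse image of $U_V$. Its complement in $Q$ has codimension greater than $i$. It is also an open subset of a vector bundle over $U_V$, again with complement of codimension greater than $i$. So $CH^iU_V\cong CH^iU'\cong CH^iQ$. Choose a good compactification of $U'$ which maps to those of $U_V$ and $Q$. By Lemma 4.1, the composition
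$$E^iU_V\to E^iU'\to E^iQ\to CH^iQ\cong CH^iU_V$$
is defined, and it is the left inverse we want. QED

**5. A Lefschetz theorem for Chow groups.**

**Theorem 5.1** *Let $U$ be a smooth dense open subset of a normal projective variety $\overline U$ of dimension $n+c$, where $c\geq1$, and let $H$ be an ample line bundle on $\overline U$. There is a positive integer $d_0$ such that the following holds for all sufficiently large multiples $d_1,\dots,d_c$ of $d_0$. Let $X\subset U$ be cut out by very general sections of $H^{d_1},\dots,H^{d_c}$, and let $z\in CH^iU$ with $0<i<n$.*

*(a) If $2i\le n+2$ and $z|_X$ is algebraically equivalent to 0, then $z$ maps to 0 in $E^iU$.*

*(b) If $2i\le n+1$ and $z|_X$ is divisible by $m$, then $z$ maps to 0 in $E^iU/m$.*

**Proof.** By Hironaka, we can obtain a good compactification $\pi:M\to\overline U$ of $U$ by blowing up centers outside $U$. Then there are a positive integer $d_0$ and an effective divisor $D_0$ supported on $M-U$ such that $L=\pi^*H^{d_0}(-D_0)$ is very ample.

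Let $Y\subset M$ be the geometric generic complete intersection of sections of the line bundles $L^{d_k/d_0}$. We take the degrees so large that sections 2 and 3 apply to $M$ and to each boundary component $D$. This bound does not depend on $z$ or $m$. Since $Z^i_{\rm alg}U$ is countable, we can treat one $z$ and one $m$ at a time. In (a), put $m=0$.

Since $\overline U$ is normal, a section of $L^{d_k/d_0}$ gives a section of $H^{d_k}$ with the same zero scheme in $U$. So $Y\cap U$ is a smooth geometric fiber of the family of complete intersections in $U$. By Lemma 1.1(b), the hypothesis on the very general $X$ implies that $z$ is 0 in $Z^i_{\rm alg}(Y\cap U)/m$.

Extend $z$ to a class $\overline z\in CH^iM$. By the localization sequence, we have
$$\overline z|_Y=m\gamma+\sum_D\iota_{D*}\gamma_D$$
modulo algebraic equivalence. Here $\gamma$ has codimension $i$ on $Y$, and $\gamma_D$ has codimension $i-1$ on $Y\cap D$. Lemma 2.2 turns this into an equality in $H^{2i}(M,\mathbf Q)$:
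$$[\overline z]=m\,a(\gamma)+\sum_D\iota_{D*}a(\gamma_D).$$

Now $Y\cap D$ has dimension $n-1$, and $2i\le n+2$ means that $2(i-1)\le(n-1)+1$. So the classes $a(\gamma_D)$ are integral, by Theorem 3.1. This proves (a). If $2i\le n+1$, then $a(\gamma)$ is integral as well, which proves (b). QED

Combining this with Proposition 4.2, we obtain the general result announced in the introduction.

**Corollary 5.2** *Let $\Gamma$ be a finite group such that $B\Gamma$ has the Chow Künneth property, and let $V$ be an $n$-free representation. Let $X\subset U_V$ be a very general Godeaux–Serre variety of dimension $n$ whose degrees are sufficiently large and divisible. For $i<n$, the map*
$$CH^i(B\Gamma\times B\mathbf G_m)\to Z^i_{\rm alg}X$$
*is injective if $2i\le n+2$, and it is injective modulo every integer if $2i\le n+1$.*

For example, take $\Gamma=\mathbf Z/m$ and $n=4$. Then $CH^3(B\Gamma\times B\mathbf G_m)=\mathbf Z\oplus(\mathbf Z/m)^3$, whereas $H^6(X,\mathbf Z)\cong H_2(X,\mathbf Z)\cong\mathbf Z$. So the Griffiths group of 1-cycles on $X$ contains $(\mathbf Z/m)^3$.

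**6. An affine variety on which Totaro's cycle has degree one.** Identify $\mathbf R^4$ with the quaternions. The group $G\subset SO(4)$ of [**15**], section 5, consists of the maps $x\mapsto yxz^{-1}$ with $y,z\in\{\pm1,\pm i,\pm j,\pm k\}$. As a group of matrices, $G=G_0\rtimes\Pi$. Here $G_0$ is the group of diagonal matrices with entries $\varepsilon_j=\pm1$ and determinant 1, and $\Pi$ is generated by the permutations $\sigma=(12)(34)$ and $\tau=(14)(23)$.

Let $B$ be the standard representation, and let $A$ be the 3-dimensional summand of $\Lambda^2B$ used in [**15**]. (The computation below works for either summand.) Totaro's class is $C=c_2A-c_2B$. For $r\geq0$, put
$$\Gamma_r=G\times(\mathbf Z/2)^r,\qquad\alpha_r=C\,y_1\cdots y_r\in CH^{r+2}B\Gamma_r,$$
where $y_l$ is the first Chern class of the sign character of the $l$th factor $\mathbf Z/2$. Thus $\alpha_0=C$ and $\alpha_1=\alpha$.

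In this section we work over an algebraically closed field $k$ of characteristic not 2. Let $V_0$ be the representation of $\Gamma_r$ with coordinates
$$x_1,\dots,x_4,\quad u,\ v,\quad p_1,q_1,\dots,p_r,q_r,$$
where the action is as follows.

- The $x_j$ are the coordinates of $B$.
- On $(u,v)$ the group acts through $\Pi$, with $\sigma(u,v)=(-u,v)$ and $\tau(u,v)=(u,-v)$.
- On $p_l$ and $q_l$ it acts by the $l$th sign character.

Put $t=u^2$. For a polynomial $\lambda(u,v)$, write $\lambda_1=\lambda$, $\lambda_2=\sigma\lambda$, $\lambda_3=\sigma\tau\lambda$ and $\lambda_4=\tau\lambda$. Then $\Pi$ permutes the $\lambda_j$ just as it permutes the $x_j$. Let $\theta=1+u+v$, and
$$g_1=\theta_4(x_1^2-1)-\theta_1(x_4^2-1),\qquad g_2=\theta_3(x_2^2-1)-\theta_2(x_3^2-1).$$
The element $\sigma$ interchanges $g_1$ and $g_2$, and $\tau$ changes the signs of both. So the following $r+3$ equations are invariant:
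$$v^2-u^2=1,\qquad v(g_1+g_2)=0,\qquad uv(g_1-g_2)=0,\qquad p_l^2-tq_l^2=1.\tag{1}$$

Let $\widetilde W$ be the subscheme they define in the open set $uvx_1x_2x_3x_4\neq0$ of $V_0$. On $\widetilde W$ we have $\theta_1\theta_4=2u$ and $\theta_2\theta_3=-2u$, so the $\theta_j$ are units. Differentiating with respect to $v$, $x_1$, $x_2$, $p_l$ and $q_l$ shows that the equations (1) have independent differentials on $\widetilde W$. The group $\Gamma_r$ acts freely. So $W=\widetilde W/\Gamma_r$ is a smooth affine variety of dimension $r+3$, with a $\Gamma_r$-torsor.

Use primes for the coordinates on a second copy of $V_0$. The functions
$$\sum_j\lambda_jx_jx_j'\ \ (\lambda=1,u,v,uv),\qquad uu',\qquad vv',\qquad p_lp_l'-tq_lq_l',\qquad p_lq_l'-q_lp_l'\tag{2}$$
are invariant. They are linear in the primed variables, with determinant a unit on $\widetilde W$. In particular, the first four of them trivialize the vector bundle on $W$ associated to $B$.

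**Proposition 6.1** *The class $\alpha_r$ is nonzero in $CH^{r+2}W/2$. If $k=\mathbf C$, it is nonzero in $E^{r+2}W/2$.*

**Proof.** We first describe the generic fiber $W_K$ of $t:W\to\mathbf A^1$, where $K=k(t)$. The field $K'=K(u,v)=K(\sqrt t,\sqrt{t+1})$ is Galois over $K$ with group $\Pi$. Write $N$ for its norm, so that $N(\theta)=-4t$.

By (1), we have $x_j^2=1+\theta_j(a+bu_j)$ for unique invariant functions $a$ and $b$. The $G_0$-invariant polynomials in the $x_j$ are generated by the $x_j^2$ and $w=x_1x_2x_3x_4$. Also, the quotient of the conic $p^2-tq^2=1$ by $\pm1$ is $\mathbf P^1-\{p^2=tq^2\}$. Hence
$$W_K=\{(a,b,w):w^2=N(1+\theta(a+bu))\neq0\}\times\big(\mathbf P^1-\{p^2=tq^2\}\big)^r.$$
This is an open subset of the projective variety $\overline W_K$ defined as the product of $(\mathbf P^1)^r$ with the double plane
$$w^2=N(s+\theta(a+bu)).$$

We claim that the residue field $\kappa$ of every point of $\overline W_K-W_K$, closed or not, contains a quadratic extension of $K$. Suppose that it does not. Then $K'\otimes_K\kappa$ is a field. The elements $1,\theta,\theta u$ are linearly independent over $K$, so the norm above is nonzero at our point. That is, $w\neq0$. So either $s=0$ or $p_l^2=tq_l^2$ for some $l$. In the first case $w^2=-4t(a^2-tb^2)^2$, and so $-t$ is a square in $\kappa$. In the second case $t$ is a square in $\kappa$. Either way we have a contradiction, and the claim is proved.

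Thus all closed points of $\overline W_K-W_K$ have even degree. It follows that the degree gives a homomorphism
$$CH^{r+2}W\to CH_0W_K\to\mathbf Z/2.$$

Now we compute $\alpha_r$ on $W$. A character of $G$ which is trivial on $G_0$ gives a trivial line bundle, because $u$ and $v$ are units. The representation $A$ is spanned by
$$e_1\wedge e_2\pm e_3\wedge e_4,\qquad e_1\wedge e_3\mp e_2\wedge e_4,\qquad e_1\wedge e_4\pm e_2\wedge e_3,$$
and each of these vectors spans a $G$-stable line. So on $W$ we have $A=L_2\oplus L_3\oplus L_4$, where $L_j$ is the line bundle of any character restricting to $\varepsilon_1\varepsilon_j$ on $G_0$. In particular, $L_2\otimes L_3\cong L_4$.

The semi-invariant functions $x_1x_4\pm x_2x_3$ give two sections of $L_4$ without common zeros. So $c_1(L_4)^2=0$. Since $B$ is trivial on $W$, we get
$$C=c_1(L_2)c_1(L_3)+c_1(L_4)^2=c_1(L_2)c_1(L_3).$$
Thus $\alpha_r$ is the top Chern class of a sum of line bundles which has a section with zero scheme
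$$x_1x_2=x_3x_4,\qquad x_1x_3=x_2x_4,\qquad q_1=\dots=q_r=0.$$

Since the $x_j$ are units, the first two equations are equivalent to $x_1^2=x_4^2$, $x_2^2=x_3^2$ and $w=x_1^2x_2^2$. We also have
$$x_1^2-x_4^2=2v(a+bu),\qquad x_2^2-x_3^2=2v(a-bu).$$
So in $W_K$ the zero scheme is the single reduced $K$-point $a=b=0$, $w=1$, $q_l=0$. It has degree 1, which proves the first statement.

Let $k=\mathbf C$. Choose a good compactification $M$ of $W$ on which $t$ is a morphism to $\mathbf P^1$, and whose generic fiber maps to $\overline W_K$. Let $f\in H^2(M,\mathbf Z)$ be the class of a fiber of $t$. On each boundary component $D$, the map $t$ is either constant or, by the claim, factors through a double cover of $\mathbf P^1$. So $f|_D$ is divisible by 2. Therefore $x\mapsto\int_Mx\cup f$ induces a homomorphism $E^{r+2}W\to\mathbf Z/2$, and it sends $\alpha_r$ to 1. QED

**7. Totaro's cycles in the smallest dimension.** By [**15**], section 5, the class of $C$ in $H^4(BG,\mathbf Z)$ is twice the Euler class. So $C$ maps to 0 in mod 2 cohomology. For $r\geq1$, we have $2\alpha_r=0$, and $\alpha_r$ maps to 0 in integral cohomology.

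On a Godeaux–Serre variety of dimension other than $2r+3$, the relevant intermediate Jacobian is 0, since a complete intersection has no odd cohomology outside the middle degree. So for $r\geq1$, the cycle $\alpha_r$ is 0 in the Deligne cohomology of such a variety. This applies in particular in dimension $r+3$.

In the next theorem, Chow groups are taken over $\mathbf C$. Complete intersections in $X$ are taken with respect to the ample line bundle to which $O(1)$ descends.

**Theorem 7.1** *Let $r\geq0$ and $n_0\geq r+3$. There is a Godeaux–Serre variety $X$ of dimension $n_0$ for the group $\Gamma_r$, defined over $\mathbf Q$, on which $\alpha_r$ is not divisible by 2. In particular, $\alpha_r$ is not algebraically equivalent to 0 on $X$.*

*Moreover, let $r+3\le n<n_0$. For all sufficiently large degrees, $\alpha_r$ is not divisible by 2 on the very general complete intersection of dimension $n$ in $X$. The same holds for a Zariski dense set of such complete intersections defined over $\mathbf Q$.*

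The cases $(r,n_0)=(0,3)$ and $(1,4)$ are Theorems 7.1 and 7.2 of [**15**] with dimensions 3 and 4 in place of 7 and 15. The case $(r,n_0,n)=(1,15,4)$ is Totaro's prediction for this $X$.

**Proof.** Let $V=\mathbf C\oplus V_0^{\oplus h}$ with $h>n_0$, and let $x_0$ be the coordinate on the trivial summand. No nontrivial element of $\Gamma_r$ acts on $V_0$ by a scalar. So every eigenspace of such an element in $V$ has codimension at least $h$, and $V$ is $n_0$-free.

Take the equations (1) on the first copy of $V_0$, and set the functions (2) equal to 0 on each of the other copies. This gives $\dim P(V)-(r+3)$ invariant polynomials $F_k$ with integer coefficients, of degree at most 5. On the open set $uvx_1x_2x_3x_4\neq0$ of $V_0^{\oplus h}$, they cut out $\widetilde W$ transversely, in every characteristic other than 2. Using $x_0$, we can homogenize each $F_k$ to an invariant form of any degree at least 5.

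The invariant integral forms congruent to $F_k$ modulo 3 are Zariski dense among all invariant forms of the same degree. So we can replace the first $\dim P(V)-n_0$ of the $F_k$ by congruent forms, of degrees divisible by $|\Gamma_r|$, which define a Godeaux–Serre variety $X$ over $\mathbf Q$.

Invariant forms of any sufficiently large degree give a complete very ample linear system on $X$. We can therefore replace the next $n_0-n$ of the $F_k$ by congruent forms, of any sufficiently large degrees, which define a smooth complete intersection $X'\subset X$. The possible choices of $X'$ are Zariski dense. For the first statement of the theorem, take $n=n_0$ and $X'=X$. The remaining $F_k$ are left unchanged.

Consider the scheme over $\mathbf Z_3$ defined by all these forms. Take the open subset on which $x_0uvx_1x_2x_3x_4\neq0$, the action is free, and the scheme is smooth of relative dimension $r+3$. Let $\mathcal W$ be its quotient by $\Gamma_r$. The geometric special fiber of $\mathcal W$ is the variety $W$ over $\overline{\mathbf F}_3$. The generic fiber maps to $X'$, compatibly with the torsors.

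The representations that define $\alpha_r$ exist over $\mathbf Z[1/2]$, so $\alpha_r$ gives a class on $\mathcal W$. By Proposition 6.1 and Lemma 1.1(a), it is not divisible by 2 on the geometric generic fiber of $\mathcal W$. Hence it is not divisible by 2 on $X'$ over $\overline{\mathbf Q}_3\cong\mathbf C$. The statement about very general complete intersections follows from Lemma 1.1(b). QED

That proof used a special representation. The Lefschetz theorem of section 5 removes this restriction.

**Theorem 7.2** *Let $n\geq4$, and let $V$ be any $n$-free representation of $G\times\mathbf Z/2$. On a very general Godeaux–Serre variety of dimension $n$ in $U_V$ whose degrees are sufficiently large and divisible, $\alpha$ is not algebraically equivalent to 0. Likewise, for $n\geq3$ and any $n$-free representation of $G$, the class $C$ is not divisible by 2 on such a variety.*

**Proof.** Let $r=1$ in the first case and $r=0$ in the second, so that $\dim W=r+3\le n$. Since $W$ is affine, the vector bundle on $W$ associated to $V$ is globally generated. The cone over the non-free locus of $P(V)$, together with the origin, has codimension greater than $n$ in $V$. So a general section avoids this cone, and it gives a morphism $W\to U_V$ compatible with the torsors.

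By Proposition 6.1 and Lemma 4.1(a), the class $\alpha_r$ is nonzero in $E^{r+2}U_V/2$. Now apply Theorem 5.1(a) with $i=3$, or Theorem 5.1(b) with $i=2$. QED

**8. Further comments. Remark 1.** The dimension $r+3$ in Theorem 7.1 cannot be lowered. On a Godeaux–Serre variety of dimension $r+2$, the class $\alpha_r$ is a torsion zero-cycle. The Albanese variety is trivial, and so $\alpha_r=0$ by Roitman's theorem [**12**]. For the same reason, the condition $i<n$ is necessary in Corollary 5.2.

**Remark 2.** We have not proved Corollary 5.2 in the whole conjectured range $i<n$. The first missing case is $i=4$, $n=5$. The inequality $2i\le n+2$ enters only through Theorem 3.1, whose proof tests the ambient class on thimbles and is therefore limited to degrees $2j\le n+1$. Integrality of the ambient class for all $M$ and all $j<n$ would give the whole range, with no change to section 5. For groups without the Chow Künneth property, our method applies only to classes which are nonzero in $E^iU_V$.

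**Remark 3.** Theorems 7.1 and 7.2 establish Totaro's prediction when the ambient 15-fold is very general of suitable degrees, or is one of the varieties over $\mathbf Q$ constructed above. Both proofs degenerate the ambient variety. They leave open whether $\alpha$ survives on very general fourfolds inside *every* Godeaux–Serre variety of dimension 15 for $G\times\mathbf Z/2$.
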